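# Complete flats and the optimal rank bound from asymptotic cones

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\gamma$ be a lift of a closed geodesic in a closed smooth manifold of nonpositive curvature. Suppose that its limit in some asymptotic cone is the axis of a bi-Lipschitz copy of $\mathbb R^n$, $n\ge2$. It was known that $\gamma$ then bounds a flat half-plane, and so has rank at least $2$. We prove that $\gamma$ is parallel to a line in a *complete* flat plane, and that its rank is at least $\min(n,3)$. This bound is optimal for every $n$. We also show that the rank is at least $n$ when $\gamma$ lies in a Morse $n$-quasiflat. All but the last statement extend to periodic flats of any dimension.

## 1. Results

The *rank* $\operatorname{rk}\gamma$ of a geodesic in a Hadamard manifold is the dimension of its space of parallel Jacobi fields. Two flats are *parallel* if they are at finite Hausdorff distance.

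Let $\Gamma$ act geometrically (properly discontinuously and cocompactly, by isometries) on a proper CAT(0) space $X$. An $m$-flat $F$, $m\geq1$, is *periodic* if some subgroup $A\cong\mathbb Z^m$ of $\Gamma$ acts on it as a lattice of translations. By Bieberbach's theorem, this holds exactly when the stabilizer of $F$ is cocompact on $F$. For the universal cover of a closed manifold, $\Gamma$ is the deck group.

We write $X_\omega$ for an asymptotic cone based at a point of $F$, and $F_\omega$ for the limit of $F$.

### Previous results

Francaviglia and Lafont [FL1, Theorem 1.2] proved the following. If a geodesic $\gamma$ of a Hadamard manifold is translated by an isometry, and $\gamma_\omega$ is the image of an axis under a bi-Lipschitz embedding $\mathbb R^2\to X_\omega$, then $\operatorname{rk}\gamma\ge2$.

The strongest versions I know concern an $m$-flat $F$ with cocompact stabilizer in a proper CAT(0) space.

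* If $F_\omega$ bounds a bi-Lipschitz half-space, then $F$ bounds a flat half-space [FL2, Theorem C]. For $m=1$ this goes back to Kapovich and Leeb [KL, Proposition 3.3].
* $F$ bounds a flat half-space if and only if it is not a Morse quasiflat. This is due to Huang, Kleiner and Stadler [HKS1, §1.6].

These results give half of a flat and one extra dimension. An example in [FL2, §3] shows that, in general proper CAT(0) spaces, even an isometric flat in the cone need not produce a complete flat in $X$.

### New results

**Theorem 1.** *Let $X$ be the universal cover of a closed smooth manifold of nonpositive curvature, and let $F\subset X$ be a periodic $m$-flat. Suppose that for some asymptotic cone there is a bi-Lipschitz embedding $\phi:\mathbb R^n\to X_\omega$ with $\phi(\mathbb R^m\times0)=F_\omega$.*

*(a) If $n\ge m+1$, then some complete $(m+1)$-flat of $X$ contains a flat parallel to $F$.*

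*(b) If $n\ge m+2$, then there are infinitely many pairwise nonparallel such $(m+1)$-flats, and every geodesic in $F$ has rank at least $m+2$.*

*(c) The rank bound is optimal. For all $m\ge1$ and $n\ge m+2$ there is an example in which the hypothesis holds in every asymptotic cone, and $F$ contains a geodesic of rank exactly $m+2$.*

The compact quotient is the setting of the main applications in [FL1], but it is not assumed in their Theorem 1.2. It cannot be dropped from (a); see Example 5.3.

Parts (a) and (b) follow from the next two theorems.

**Theorem 2 (completing half-flats).** *Let $F$ be a periodic $m$-flat in the universal cover of a closed smooth manifold of nonpositive curvature. Every flat half-space bounded by $F$ is at finite Hausdorff distance from one half of a complete $(m+1)$-flat.*

Combined with [HKS1], this shows that $F$ is either Morse or parallel to a subflat of an $(m+1)$-flat.

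For analytic metrics Theorem 2 follows from analytic continuation, but flat strips of smooth metrics need not extend. Nor can the flat be obtained from the flat torus theorem. For example, an element of a cocompact lattice in $\operatorname{Isom}(\mathbb H^2\times\mathbb H^2)$ may act hyperbolically on one factor and as an irrational rotation on the other. Its axis bounds half-planes, yet none of its nontrivial powers lies in a $\mathbb Z^2$. Our proof applies Smith theory to this rotational part.

A *collar* of $F_\omega$ is a bi-Lipschitz embedding $\psi:\mathbb R^m\times[0,1]\to X_\omega$ with $\psi(\mathbb R^m\times0)=F_\omega$. Two collars are *disjoint* if their images meet only in $F_\omega$. Let $\nu(F)\in\{0,1,2,\dots,\infty\}$ be the number of flat half-spaces bounded by $F$.

**Theorem 3 (counting half-flats).** *Let $F$ be a periodic flat for a geometric action on a proper CAT(0) space. Then $\nu(F)\in\{0,2,\infty\}$. In every asymptotic cone, $\nu(F)$ equals the supremum of the sizes of finite families of pairwise disjoint collars of $F_\omega$.*

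The earlier results distinguish $\nu=0$ from $\nu>0$. Theorem 3 determines $\nu$.

By Theorem 1(c), detecting larger rank requires a further hypothesis. An $n$-quasiflat $Q$ is *Morse* [HKS2, Definition 1.1] if, in every asymptotic cone with arbitrary base points, the map
$$H_n(Q_\omega,Q_\omega\setminus\{q\})\to H_n(X_\omega,X_\omega\setminus\{q\})$$
is injective for all $q\in Q_\omega$. The next theorem needs no compact quotient.

**Theorem 4.** *Let $\gamma$ be a geodesic in any Hadamard manifold, translated nontrivially by an isometry. If $\gamma$ lies in a bounded neighbourhood of a Morse $n$-quasiflat, then $\operatorname{rk}\gamma\ge n$.*

The following strengthens [FL1, Corollary 6.2], whose conclusion is $\operatorname{rk}\gamma'\ge2$.

**Corollary 5.** *Let $X,X'$ be universal covers of closed smooth nonpositively curved manifolds. Suppose a quasi-isometry $X\to X'$ takes a periodic geodesic $\gamma$ to within finite Hausdorff distance of a periodic geodesic $\gamma'$.*

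1. *$\gamma$ is parallel to a line in a flat plane if and only if $\gamma'$ is.*
2. *If $\gamma$ lies in a $3$-flat, then $\operatorname{rk}\gamma'\ge3$.*
3. *If $\gamma$ lies in an $r$-flat, where $r$ is the largest dimension of a flat in $X$, then $\operatorname{rk}\gamma'\ge r$.*

This applies in particular to freely homotopic closed geodesics for two nonpositively curved metrics on one closed manifold.

## 2. Parallel sets

We use standard CAT(0) geometry from [BH]. The union $P(F)$ of the flats parallel to $F$ is closed and convex, and splits as $F\times Y$. Fix $o\in F$ and identify $Y$ with the cross-section through $o$. The flat half-spaces bounded by $F$ are the sets $F\times\rho$, where $\rho$ is a ray in $Y$ from $o$. Thus
$$\nu(F)=\#\partial Y,$$
where $\partial$ denotes the ideal boundary.

If $\ell_1,\dots,\ell_m$ are orthogonal coordinate axes of $F$, then
$$P(F)=P(\ell_1)\cap\dots\cap P(\ell_m).\tag{2.1}$$
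Indeed, write $P(\ell_1)=\mathbb R\times Y_1$. For $j>1$, a line parallel to $\ell_j$ through a point of $P(\ell_1)$ stays in this convex set and has constant $\mathbb R$-coordinate. Now use induction on $m$ inside $Y_1$.

In a Hadamard manifold, a vector tangent at $o\in\gamma$ to a flat strip bounded by $\gamma$ extends to a parallel Jacobi field along $\gamma$. Hence
$$\operatorname{rk}\gamma\ \ge\ \dim\operatorname{span}\exp_o^{-1}(P(\gamma)).\tag{2.2}$$

For the rest of this section, $F$ is periodic for a geometric action of $\Gamma$ on a proper CAT(0) space. The group $A$ acts on $F\times Y$ by translations on $F$ and by isometries of $Y$ fixing $o$. Let $W\subset Y$ be its fixed set, and let $C$ be the centralizer of $A$ in $\Gamma$. We may replace $A$ by a finite-index subgroup, changing $W$ and $C$ accordingly. The first lemma is standard.

**Lemma 2.1.** *The group $C$ preserves $P(F)=F\times Y$ and its splitting, and acts by translations on the first factor. It acts cocompactly on $F\times W$.*

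*Proof.* Elements of $C$ take oriented axes of each $a\in A\setminus\{1\}$ to oriented axes of $a$. So they fix a dense subset of $\partial F$, and hence all of $\partial F$. This gives the first assertion.

By the flat torus theorem [BH, II.7.1], $F\times W$ is the set on which the displacement functions of all elements of $A$ are minimal. It is therefore $C$-invariant.

Given $x_i\in F\times W$, choose $h_i\in\Gamma$ with $h_ix_i$ bounded. For each generator $a$ of $A$, the elements $h_iah_i^{-1}$ move $o$ a bounded distance. After passing to a subsequence, they are independent of $i$. Then $h_1^{-1}h_i\in C$ moves $x_i$ into a bounded set. This proves cocompactness. ∎

**Lemma 2.2.** *Suppose $\partial Y$ is finite and nonempty. Then $Y$ lies in a bounded neighbourhood of a line $\ell\subset Y$, and a subgroup of $\Gamma$ acts cocompactly by translations on $F\times\ell$. In particular, $\#\partial Y=2$.*

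*Proof.* Replace $A$ by a finite-index subgroup fixing $\partial Y$ pointwise. All rays of $Y$ from $o$ then lie in $W$, so $\partial W=\partial Y$. Let $C_0\le C$ be the finite-index subgroup fixing $\partial Y$ pointwise.

The space $W$ is proper, unbounded and cocompact under $C_0$. Moving midpoints of long segments into a compact set shows that $W$ contains a line. The parallel set of this line in $W$ is a $C_0$-invariant product $\mathbb R\times K$. The factor $K$ is bounded, since otherwise $Y$ would contain a flat half-plane and $\partial Y$ would be infinite.

The line $\ell$ over the circumcentre of $K$ is $C_0$-invariant, and $C_0$ fixes its ends. By Lemma 2.1, $C_0$ acts cocompactly by translations on $F\times\ell$, and $W$ lies in a bounded neighbourhood of $\ell$. Thus $\partial Y=\partial W=\partial\ell$.

Suppose $y_i\in Y$ and $d(y_i,\ell)\to\infty$. Use $C_0$ to move the projections of the $y_i$ to $\ell$ into a compact set. The segments from these projections to the moved points subconverge to a ray $\rho\subset Y$ with $d(\rho(t),\ell)=t$. This contradicts $\partial Y=\partial\ell$. ∎

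## 3. Proof of Theorem 2

It suffices to show that every $\xi\in\partial Y$ is an endpoint of a line $\ell\subset Y$. The required flat is then $F\times\ell$.

We use Čech cohomology. For a locally compact space $Z$, let $Z^+$ be its one-point compactification, so that $H_c^*(Z)=\widetilde H^*(Z^+)$. If $Z$ is compact, the added point is isolated.

**Smith's theorem** [Br, Chapter III, §7]. *If a finite $p$-group acts on a compact Hausdorff space with the $\mathbb F_p$-cohomology of a point, then the fixed set has the $\mathbb F_p$-cohomology of a point.*

Steps 2 and 3 follow ideas of Ontaneda [O] on cocompact CAT(0) spaces. The stabilizer of $P(F)$ in $\Gamma$ need not act cocompactly on $Y$, and Step 1 together with Smith's theorem overcomes this.

**Step 1. After passing to a finite-index subgroup of $A$, the set $W$ is the fixed set of a finite $p$-group acting on $Y$, for some prime $p$.**

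Let $S=\exp_o^{-1}(Y)$ and $V=\operatorname{span}S\subset T_oX$. An isometry of $Y$ fixing $o$ preserves distances from $o$ and angles at $o$. It therefore preserves inner products on $S$, and extends uniquely to an element of $O(V)$.

The closure of the image of $A$ in $O(V)$ is a compact abelian Lie group. After passing to a finite-index subgroup of $A$, it is a torus $T$, possibly trivial. This torus preserves the closed set $S$, and $W=\exp_o(S\cap V^T)$.

The nonzero weights of $T$ on $V\otimes\mathbb C$ form a finite subset of $\mathbb Z^{\dim T}$. Choose a prime $p$ modulo which none of them vanishes. The finite $p$-group $T_p=\{t\in T:t^p=1\}$ then satisfies $V^{T_p}=V^T$. Through $\exp_o$, it acts on $Y$ with fixed set $W$.

**Step 2. We have $H_c^*(W;\mathbb F_p)\ne0$.**

The torsion-free group $C$ acts geometrically on $Z=F\times W$. Cover $Z$ by its open balls $B(co,R)$, $c\in C$, with $R$ large. The nerve $\mathcal N$ is locally finite, and $C$ acts freely on its simplices with finitely many orbits. Since intersections of balls are convex, $\mathcal N$ is contractible by the nerve theorem.

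The simplicial chain complex of $\mathcal N$ is a bounded complex of finitely generated free $\mathbb F_p[C]$-modules. Its $\mathbb F_p[C]$-dual is the complex of compactly supported cochains. If this dual were acyclic, it would be chain contractible, being a bounded complex of projectives. Dualizing again would give $H_0(\mathcal N;\mathbb F_p)=0$, which is false. So $H_c^*(\mathcal N;\mathbb F_p)\ne0$.

There are equivariant maps $\mathcal N\to Z\to\mathcal N$. The first exists because $Z$ is contractible, and the second comes from a partition of unity. Their composite is equivariantly homotopic to the identity, because $\mathcal N$ is a free contractible $C$-complex. These maps and this homotopy are proper, since the actions are proper and cocompact.

Hence $H_c^*(Z;\mathbb F_p)\ne0$. Finally, $H_c^{k+m}(\mathbb R^m\times W)=H_c^k(W)$.

**Step 3. If $\xi\in\partial Y$ is not an endpoint of a line in $Y$, then $Y^+$ is contractible.**

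Let $\Phi(y,t)$ be the point at distance $t$ along the ray from $y$ to $\xi$. We claim that the continuous map $\Phi:Y\times[0,\infty)\to Y$ is proper.

Otherwise there are $(y_i,t_i)$ leaving every compact set with $\Phi(y_i,t_i)$ bounded. This forces $t_i\to\infty$. The geodesics $s\mapsto\Phi(y_i,t_i+s)$, $s\ge-t_i$, then subconverge to a line in $Y$ ending at $\xi$, contrary to assumption.

Thus $\Phi$ extends to a continuous map $Y^+\times[0,\infty]\to Y^+$ that sends all added points to $\infty$. This map is a contraction of $Y^+$.

**Conclusion.** Suppose such a $\xi$ exists. The group $T_p$ acts on the compact contractible space $Y^+$ with fixed set $W^+$. Smith's theorem gives $H_c^*(W;\mathbb F_p)=0$, contradicting Step 2. ∎

The Riemannian structure was used in Step 1. I do not know whether Theorem 2 holds for all geometric actions on singular CAT(0) spaces.

## 4. Proofs of Theorem 3 and Theorem 1(a), (b)

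Lemma 2.2 gives $\nu(F)\in\{0,2,\infty\}$. Distinct rays from $o$ diverge linearly, so distinct half-spaces bounded by $F$ give disjoint collars. It remains to exclude one collar when $\nu(F)=0$, and three pairwise disjoint collars when $\nu(F)=2$.

If $\nu(F)=0$, then $Y$ is bounded, and we put $E=F$. If $\nu(F)=2$, we put $E=F\times\ell$ as in Lemma 2.2. In both cases:

* a subgroup of $\Gamma$ acts cocompactly by translations on $E$;
* $P(F)$ lies in the closed $R$-neighbourhood of $E$, for some $R$.

Choose coordinates $E_\omega=\mathbb R^m\times\mathbb R^j$, $j\in\{0,1\}$, with $F_\omega=\mathbb R^m\times0$. Write $\pi$ both for the nearest-point projection $X\to E$ and for its limit $X_\omega\to E_\omega$. Both are $1$-Lipschitz retractions.

The next lemma refines the convexity argument of [FL2, §3] by keeping track of directions in $E$.

**Lemma 4.1.** *Let $\psi$ be a Lipschitz map from an open subset of a Euclidean space to $X_\omega$. Suppose that $f=\pi\circ\psi$ is differentiable at $x$ and that $\psi(x)\notin E_\omega$. Then the image of $Df(x)$ does not contain $\mathbb R^m\times0$.*

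*Proof.* Suppose it does. For each $v\in\{\pm e_1,\dots,\pm e_m\}$ choose $w_v$ with $Df(x)w_v=v$. As $s\downarrow0$,
$$d(\psi(x+sw_v),\psi(x))=O(s),\qquad f(x+sw_v)-f(x)=sv+o(s),$$
while $d(\psi(x),E_\omega)$ is a fixed positive number.

Given $k$, first choose $s$ small. Then pass to representatives in $X$ of these finitely many points, at a sufficiently large scale. We obtain $z_k,z_k^v\in X$, numbers $s_k\to\infty$, and a constant $K$ independent of $k$, such that
$$d(z_k,E)\ge ks_k,\qquad d(z_k,z_k^v)\le Ks_k,\qquad |p_k^v-p_k-s_kv|\le s_k/k.$$
Here $p_k=\pi z_k$ and $p_k^v=\pi z_k^v$.

For large $k$, put $t_k=(R+1)/d(z_k,E)<1$ and $\varepsilon_k=Ks_kt_k$. Then $\varepsilon_k\to0$. Let $y_k$ and $y_k^v$ be the points at fraction $t_k$ along $[p_k,z_k]$ and $[p_k^v,z_k^v]$. They project to $p_k$ and $p_k^v$, and
$$d(y_k,E)=R+1,\qquad d(y_k^v,E)\le R+1+\varepsilon_k.$$
Convexity of the metric gives
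$$d(y_k,y_k^v)\le(1-t_k)\,d(p_k,p_k^v)+t_kKs_k\le d(p_k,p_k^v)+\varepsilon_k.$$
Since $\pi$ is $1$-Lipschitz, it follows that $\pi$ decreases the distance between any two points of $[y_k,y_k^v]$ by at most $\varepsilon_k$.

Apply elements of $\Gamma$ that translate $E$ to make $p_k$ bounded, and pass to a subsequence. Then $y_k\to y$ with $d(y,E)=R+1$. The segments $[y_k,y_k^v]$ converge to rays $c_v$ from $y$, and $\pi$ is isometric on each $c_v$.

The points $p_k^v$, and hence the points $y_k^v$, converge to the point of $\partial E$ in direction $v$. Therefore $\pi c_v(t)=\pi y+tv$. It follows that $d(c_v(t),c_{-v}(t))\ge2t$, so $c_v\cup c_{-v}$ is a line.

Thus $y$ lies on a line parallel to each coordinate axis of $F$. By (2.1), $y\in P(F)$. This contradicts $d(y,E)=R+1$. ∎

We use three standard facts about Lipschitz maps between Euclidean spaces.

* They are differentiable almost everywhere.
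* The derivative of a Lipschitz function vanishes almost everywhere on each level set.
* In equal dimensions, a measurable set on which the derivative is almost everywhere singular has null image. This follows from the area formula.

**The case $\nu(F)=0$.** Suppose $\psi$ is a collar. The map $\pi\circ\psi(\cdot,1):\mathbb R^m\to\mathbb R^m$ is at bounded distance from the bi-Lipschitz homeomorphism $\psi(\cdot,0)$. It is therefore proper of degree $\pm1$, and so is onto. By Lemma 4.1 its derivative is singular almost everywhere, so its image is null. This is a contradiction.

**The case $\nu(F)=2$.** Now $H=F_\omega$ is a hyperplane in $E_\omega=\mathbb R^{m+1}$. Let $\psi$ be a collar, and let
$$f=\pi\circ\psi:\mathbb R^m\times[0,1]\to\mathbb R^{m+1}.$$
This map is proper and Lipschitz. We establish three properties.

*(i) The set $f(\mathbb R^m\times1)\cap H$ is null in $H$.*

Write $f(\cdot,1)=(f',f'')$ with values in $\mathbb R^m\times\mathbb R$, and let $Z=\{f''=0\}$. If $u\in Z$, then $\psi(u,1)\notin E_\omega$. Otherwise we would have $\psi(u,1)=f(u,1)\in H$, contradicting the injectivity of $\psi$.

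At almost every $u\in Z$, the map $f(\cdot,1)$ is differentiable and $Df''(u)=0$. Lemma 4.1, applied to $\psi(\cdot,1)$, shows that $Df'(u)$ is singular at such points. Hence $f'(Z)$ is null.

*(ii) Almost every point of the image of $f$ belongs to the image of $\psi$.*

By Lemma 4.1, $Df$ is singular almost everywhere on $\{\psi\notin E_\omega\}$. So this set has null image in $\mathbb R^{m+1}$. On its complement, $f=\psi$.

*(iii) Let $B$ be an open ball centred on $H$ and disjoint from $f(\mathbb R^m\times1)$. Then the image of $f$ contains one of the two components of $B\setminus H$.*

Otherwise $f$ omits points $a^+,a^-\in B$ on opposite sides of $H$. Then $f$ is a proper homotopy in $\mathbb R^{m+1}$ that avoids $a^\pm$. It starts at a homeomorphism onto $H$, whose mod $2$ intersection number with $[a^-,a^+]$ is $1$. It ends at a map that misses this segment. This contradicts the homotopy invariance of the intersection number.

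Now suppose there are three pairwise disjoint collars $\psi_i$, and put $f_i=\pi\circ\psi_i$. By (i), some point of $H$ misses all three closed sets $f_i(\mathbb R^m\times1)$. Choose a ball $B$ around this point that also misses them.

By (iii), two of the $f_i$ cover the same component of $B\setminus H$. By (ii), almost every point of that component lies in both corresponding collars. This contradicts disjointness and proves Theorem 3. ∎

**Proof of Theorem 1(a), (b).** If $n\ge m+1$, then $\phi$ restricts to a collar. So $\nu(F)>0$, and Theorem 2 gives (a).

If $n\ge m+2$, distinct unit vectors $v\in\mathbb R^{n-m}$ give pairwise disjoint collars $(u,t)\mapsto\phi(u,tv)$. So $\partial Y$ is infinite. By §3, each of its points is an endpoint of a line in $Y$. This gives infinitely many pairwise nonparallel $(m+1)$-flats.

Finally, let $\gamma\subset F$ be a geodesic and take $o\in\gamma$. The initial vectors of three distinct rays of $Y$ from $o$ span a space of dimension at least $2$, orthogonal to $T_oF$. Since $P(F)\subset P(\gamma)$, inequality (2.2) gives $\operatorname{rk}\gamma\ge m+2$. ∎

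## 5. Optimality

Fix $n\ge3$. We construct a periodic geodesic of rank $3$ that lies at finite Hausdorff distance from the axis of an $n$-quasiflat. Define the *comb*
$$\mathcal W=(\mathbb R\times\{0\})\cup(\mathbb Z\times\mathbb R^{n+1})\subset\mathbb R\times\mathbb R^{n+1},$$
with its path metric. The distance from $(b,w)$ to $(b',w')$ is $|w-w'|$ if $b=b'$, and $|w|+|b-b'|+|w'|$ otherwise.

The next proof uses a coloured cover, a familiar device for embedding spaces into products of trees; compare [LS].

**Lemma 5.1.** *There is a bi-Lipschitz embedding $u:\mathbb R\times\mathbb R^{n-1}\to\mathcal W^3$ such that $u(t,0)$ is at uniformly bounded distance from $((t,0),(t,0),(t,0))$.*

*Proof.* We first construct functions $\chi_i,s_i$, $i=0,1,2$, on $\{(t,r):r\ge1\}$, and a constant $L$, such that:

1. $\chi_i\ge0$, $\sum\chi_i=1$, and $\chi_i$ is locally Lipschitz with $|\nabla\chi_i|\le L/r$;
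2. $s_i$ is $L$-Lipschitz and $|s_i|\le Lr$;
3. $t-s_i(t,r)\in\mathbb Z$ wherever $\chi_i>0$.

Regard $\{r>0\}$ as the hyperbolic plane. Lift to it the barycentric subdivision of a geodesic triangulation of a closed hyperbolic surface. The vertices have three colours, and each triangle has one vertex of each colour. In the hyperbolic metric, the barycentric coordinate functions $\beta_v$ are uniformly Lipschitz and have supports of uniformly bounded diameter. Put
$$\theta_i=\sum_{v\text{ of colour }i}\max(\beta_v-\tfrac14,0),\qquad \chi_i=\frac{\theta_i}{\theta_0+\theta_1+\theta_2}.$$
The denominator is at least $1/12$, so (1) holds.

Let $U_v=\{\beta_v>1/4\}$, and let $t_v$ be the first coordinate of $v$. For $v$ of colour $i$, define $s_i=t-\lfloor t_v\rfloor$ on $U_v\cap\{r\ge1\}$. The bound on hyperbolic diameters gives $|s_i|\le Lr$, for suitable $L$.

Distinct sets $U_v,U_{v'}$ of one colour are uniformly separated in the hyperbolic metric, since $\beta_v$ vanishes on $U_{v'}$. Points of these two sets at heights $r,r'$ are therefore at Euclidean distance at least $c\max(r,r')$, for a fixed $c>0$. Hence $s_i$ is Lipschitz on its domain. Extend it to a Lipschitz function on $\{r\ge1\}$ and truncate at $\pm Lr$. After enlarging $L$, both (2) and (3) hold.

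For $(t,x)\in\mathbb R\times\mathbb R^{n-1}$, put $r=1+|x|$ and evaluate $\chi_i,s_i$ at $(t,r)$. Define
$$b_i=t-s_i,\qquad w_i=\chi_i\cdot(s_i,x,r)\in\mathbb R^{n+1},\qquad u=(b_i,w_i)_{i=0,1,2}.$$
By (3), $u$ takes values in $\mathcal W^3$. By (1) and (2), it is Lipschitz for the ambient Euclidean metric. Considering images of segments shows that it is also Lipschitz for the path metric.

For the lower bound, let $\delta$ be the Euclidean distance between $u(t,x)$ and $u(t',x')$. Primes will denote values at $(t',x')$. Summing the $w_i$ gives
$$|x-x'|\le3\delta,\qquad |r-r'|\le3\delta.$$
Consequently
$$r'|\chi_i-\chi_i'|\le|\chi_ir-\chi_i'r'|+\chi_i|r-r'|\le4\delta,$$
and then
$$\chi_i|s_i-s_i'|\le|\chi_is_i-\chi_i's_i'|+|\chi_i-\chi_i'|\,|s_i'|\le(1+4L)\delta.$$
Choose $i$ with $\chi_i\ge1/3$. We obtain
$$|t-t'|\le|b_i-b_i'|+|s_i-s_i'|\le(4+12L)\delta.$$
The path metric dominates the Euclidean metric, so $u$ is bi-Lipschitz. Finally, when $x=0$ we have $|b_i-t|\le L$ and $|w_i|\le L+1$. ∎

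Next we use the classical doubling construction, due to Heintze. Take a noncompact finite-volume hyperbolic manifold of dimension $n+2$ and a closed geodesic in it. Far out in each cusp, replace the warping function $e^{-s}$ by a smooth positive convex function that is eventually constant. Cut off the cusps and double.

The result is a closed nonpositively curved manifold $N$. Its universal cover $\widetilde N$ contains an $(n+1)$-flat $E$, lifted from a cusp cross-section. It also contains a periodic geodesic $c$ along which all sectional curvatures are $-1$. In particular, $\operatorname{rk}c=1$.

**Lemma 5.2.** *There are $\lambda>0$ and a quasi-isometric embedding $j:\mathcal W\to\widetilde N$ with $j(b,0)=c(\lambda b)$.*

*Proof.* Let $\pi$ now be the nearest-point projection to $c$. A periodic geodesic that bounds no flat half-plane is contracting [BF, Theorem 5.4]. We use the following standard consequence (see [BF, §3]). There is $B>0$ such that, whenever $d(\pi z,\pi z')\ge B$, the segment $[z,z']$ passes within $B$ of both $\pi z$ and $\pi z'$. By convexity, it then passes within $B$ of every point of $[\pi z,\pi z']$.

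First, $\pi(E)$ is bounded. Otherwise take $z,z'\in E$ with $d(\pi z,\pi z')>20B$, and translate $[z,z']$ orthogonally inside $E$ by distance $3B$. The projections of the endpoints move by at most $3B$. So both segments pass within $B$ of the midpoint of $[\pi z,\pi z']$, although they are $3B$ apart. This is impossible.

Choose an isometry $e:\mathbb R^{n+1}\to E$, and choose $R$ so that $e(0)$ and $\pi(E)$ lie within $R$ of $c(0)$. Let $a$ be a deck transformation translating $c$ by $\lambda\ge B+2R$. Define
$$j(b,0)=c(\lambda b),\qquad j(b,w)=a^be(w)\quad(w\ne0).$$
For $z=j(b,w)$ we have
$$d(\pi z,c(\lambda b))\le R,\qquad \big|d(z,c(\lambda b))-|w|\big|\le R,\qquad d(z,c)\ge|w|-2R.$$

Let $z'=j(b',w')$. If $b=b'$, then $d(z,z')$ is within $R$ of $|w-w'|$. If $b\ne b'$, then
$$\lambda|b-b'|-2R\le d(z,z')\le|w|+\lambda|b-b'|+|w'|+2R.$$
In the latter case $[z,z']$ comes within $B$ of $c$, because either one endpoint lies on $c$ or $b,b'$ are distinct integers. Hence also
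$$d(z,z')\ge|w|+|w'|-4R-2B.$$
These inequalities prove the lemma. ∎

**Proof of Theorem 1(c).** In $\widetilde N^3$, consider the periodic geodesic
$$\gamma(t)=\big(c(t/\sqrt3),\,c(t/\sqrt3),\,c(t/\sqrt3)\big).$$
A parallel Jacobi field along $\gamma$ is a triple of parallel Jacobi fields along $c$. So $\operatorname{rk}\gamma=3$.

The map $(j\times j\times j)\circ u$ is a quasi-isometric embedding of $\mathbb R^n$. It takes the first axis to within finite Hausdorff distance of $\gamma$. In every asymptotic cone it induces a bi-Lipschitz embedding taking that axis onto $\gamma_\omega$.

This settles $m=1$. For general $m$, use the example for $n-m+1$, multiply by a flat $(m-1)$-torus, and take $F=\gamma\times\mathbb R^{m-1}$. The geodesic $\gamma\times\{0\}$ has rank $m+2$. ∎

**Example 5.3 (the compact quotient is needed).** Let $h\ge1$ be a smooth convex function on $\mathbb R^2$ that equals $1$ exactly on the closed quadrant $D=[0,\infty)^2$. The metric $|dx|^2+h(x)^2dt^2$ makes $\mathbb R^2\times\mathbb R$ a Hadamard manifold. The geodesic $\gamma(t)=(0,t)$ is translated by isometries.

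The planes $t=\text{const}$ are totally geodesic and orthogonal to $\gamma$. So a unit-speed line parallel to $\gamma$ has the form $(x(t),t)$, which forces $x$ to be constant with $h(x)=1$. Thus $P(\gamma)=D\times\mathbb R$.

The boundary of this set is a bi-Lipschitz plane with axis $\gamma$, so the hypotheses of [FL1, Theorem 1.2] hold. But $D$ contains no line. Hence no flat plane contains a line parallel to $\gamma$.

## 6. Proofs of Theorem 4 and Corollary 5

For $Q\subset X$, let $\Lambda(Q)\subset\partial X$ be its set of accumulation points in the cone topology. We use the following result of Huang, Kleiner and Stadler [HKS2, Theorem 1.3, the discussion following it, and Remark 1.4].

> If $Q$ is a Morse $n$-quasiflat in a proper CAT(0) space, then the Euclidean cone over $\Lambda(Q)$, taken with the Tits metric, is bi-Lipschitz homeomorphic to $\mathbb R^n$.

In particular, $\Lambda(Q)$ is compact in the Tits metric. Changing $Q$ by a finite Hausdorff distance affects neither $\Lambda(Q)$ nor the Morse property, and we allow such changes.

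**Proof of Theorem 4.** Let $g\gamma(t)=\gamma(t+\lambda)$ with $\lambda>0$, and put $o=\gamma(0)$. Let $Q$ be a closed Morse $n$-quasiflat with $\gamma$ in a bounded neighbourhood of $Q$.

*Step 1. If $\eta\in\partial X$, $k_i\to+\infty$ and $g^{k_i}\eta\to\zeta$, then $\zeta\in\partial P(\gamma)$.*

This is a standard observation. By comparison for triangles with one ideal vertex, the function $\alpha(t)=\angle_{\gamma(t)}(\eta,\gamma(+\infty))$ is nondecreasing. Hence
$$\angle_{\gamma(t)}(\zeta,\gamma(+\infty))=\lim_i\alpha(t-k_i\lambda)=\alpha(-\infty)$$
is independent of $t$.

If this angle is $0$ or $\pi$, then $\zeta$ is an endpoint of $\gamma$. Otherwise the equality case of the comparison [BH, II.9.3] shows that the rays from any two points of $\gamma$ to $\zeta$ bound a flat half-strip. These rays therefore sweep out a flat half-plane bounded by $\gamma$.

*Step 2. There is a Morse $n$-quasiflat whose limit set $\Lambda$ satisfies $g^{k_i}\Lambda\to\Lambda$ for some $k_i\to+\infty$.* Convergence here is Hausdorff convergence for the cone topology.

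Let $\mathcal Q$ be the closure of $\{g^kQ:k\in\mathbb Z\}$ in the Chabauty topology on closed subsets of $X$. It is compact and metrizable. All the sets $g^kQ$ meet a fixed ball around $o$. Taking ultralimits of recentred parametrizations shows that every $Q'\in\mathcal Q$ is an $n$-quasiflat.

Each $Q'$ is also Morse. Given base points $y_i$ and scales $\lambda_i\to\infty$, choose $l_i$ so that $g^{l_i}Q$ and $Q'$ are within distance $1$ of each other on $B(y_i,i\lambda_i)$. The corresponding asymptotic cone of the pair $(X,Q')$ is isometric to the cone of $(X,Q)$ with base points $g^{-l_i}y_i$.

The map $Q'\mapsto\Lambda(Q')$ is $g$-equivariant, and it is Borel. To see the latter, let $K_R(Q')$ be the closure of $Q'\setminus\overline B(o,R)$ in $X\cup\partial X$. The map $K_R$ is lower semicontinuous, hence Borel, and $\Lambda(Q')$ is the Hausdorff limit of $K_R(Q')$ as $R\to\infty$.

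Choose a $g$-invariant probability measure on $\mathcal Q$. Push it forward to the compact metrizable space of nonempty closed subsets of $\partial X$. By Poincaré recurrence, $\Lambda(Q')$ is recurrent for almost every $Q'$. This proves Step 2.

*Step 3. Conclusion.*

Let $\zeta\in\Lambda$. There are $\eta_i\in\Lambda$ with $g^{k_i}\eta_i\to\zeta$. By Tits compactness we may assume that $\eta_i\to\eta$ in the Tits metric $d_T$. Since
$$\angle_o(g^{k_i}\eta_i,g^{k_i}\eta)\le d_T(\eta_i,\eta)\to0,$$
we also have $g^{k_i}\eta\to\zeta$. Step 1 now gives $\Lambda\subset\partial P(\gamma)$.

Let $v_\zeta\in T_oX$ be the unit vector pointing to $\zeta$. The map $(t,\zeta)\mapsto tv_\zeta$ is a continuous injection of the Euclidean cone over $\Lambda$ into the vector space $\operatorname{span}\exp_o^{-1}(P(\gamma))$. That cone is homeomorphic to $\mathbb R^n$. By invariance of domain, the vector space has dimension at least $n$. Inequality (2.2) finishes the proof. ∎

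**Proof of Corollary 5.** The quasi-isometry induces a bi-Lipschitz homeomorphism of asymptotic cones taking $\gamma_\omega$ onto $\gamma'_\omega$. Parallel lines have the same limit in the cone. So (1) and (2) follow from Theorem 1(a) and (b).

In a cocompact proper CAT(0) space, the largest dimension $r$ of a flat equals the asymptotic rank [K, Theorem C]. Hence every $r$-flat is Morse [HKS1, §1.6]. The Morse property is invariant under quasi-isometries by its definition. So (3) follows from Theorem 4. ∎
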